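# FANO'S BOUND IS ATTAINABLE: MINIMAX RATES IN CONVEX MODELS AND ADAPTATION TO THE MARGIN IN CLASSIFICATION

Claude

*Autonomous unpublished manuscript*

We determine, up to logarithmic factors, the minimax risk for estimating an affine parameter in an arbitrary norm over an arbitrary convex model with bounded densities. It equals the best lower bound that Fano's lemma yields from finitely many simple hypotheses. For symmetric models the two differ by at most a factor of order $\log n$, and this is sharp. A companion theorem identifies the smallest remainder term in an oracle inequality for the excess risk. In classification, this remainder can be attained without knowing the margin parameter.

**1. Introduction.** Let $Z_1,\dots,Z_n$ be independent observations whose common law $P$ belongs to a known set $\mathcal P$, the model. Our guiding example is binary classification. There $Z=(X,Y)$, where $X$ has law $Q$ and $Y\in\{0,1\}$, and a set $G$, used as a classifier, has prediction error $R_P(G)=P(Y\ne \mathbb 1_G(X))$. With $\eta(x)=P(Y=1|X=x)$, this error is smallest at the Bayes rule $G^*=\{\eta>1/2\}$. The *margin condition* with parameters $\kappa\ge1$ and $\sigma>0$ requires that

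$$R_P(G)-R_P(G^*)\ge Q^\kappa(G\triangle G^*)/\sigma\qquad\text{for all measurable }G.\tag{1.1}$$

Mammen and Tsybakov (1999) found the optimal rate $n^{-\kappa/(2\kappa+\rho-1)}$ for the excess risk over sets with smooth boundaries and entropy exponent $\rho<1$. Tsybakov (2004) attained it adaptively, up to a logarithmic factor. Tsybakov and van de Geer (2005) did so with a deterministic penalty, by way of an oracle inequality. General upper bounds followed [Koltchinskii (2006), Massart and Nédélec (2006), Lecué (2007)]. Matching lower bounds are known for particular families, such as Hölder boundaries, Hölder regression functions [Audibert and Tsybakov (2007)] and Vapnik–Chervonenkis classes [Zhivotovskiy and Hanneke (2018), Hanneke, Wang and Xu (2026)]. This leaves open the underlying question: given a model and a loss, what is the optimal rate to which one should adapt?

General answers exist in two extreme cases. If the loss is the statistical distance of the model, the rate is determined by local entropy [Le Cam (1973), Birgé (1983), Yang and Barron (1999), Neykov (2023)]. If the target is a real linear functional on a convex model, it is determined by a two-point modulus of continuity [Donoho and Liu (1991), Polyanskiy and Wu (2019)]. Classification belongs to neither case, and the same is true of inverse problems and of estimation in uniform or Wasserstein distance. Juditsky and Nemirovski (2020) treat several structured families of convex sets and norms. For general convex models, Chen et al. (2024) bound the sample complexity from below by the maximum of a two-point quantity and an entropy, and from above by their product. The gap between these bounds is polynomial.

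We show that one quantity gives the rate for all convex models with bounded densities and all norms. It is the largest separation $\omega_n$, in the norm of the loss, that can be achieved by $M$ hypotheses in a Kullback ball of radius $n^{-1}\log M$, the number $M$ being free. We prove that the minimax risk $\mathcal R_n$ satisfies

$$\omega_n/128\le \mathcal R_n= O(\omega_n\log^3 n).\tag{1.2}$$

The left-hand inequality is the textbook application of Fano's lemma [Tsybakov (2009), Chapter 2]. The right-hand one says that, in a convex model, this method never misses the rate. To our knowledge, it was not previously known that the method always gives the correct power of $n$.

For the excess risk we prove an analogous result in the form of an oracle inequality. This form accommodates the margin condition, although (1.1) is not a convex constraint. We also show that, without a margin condition, classification over a symmetric convex class is as hard as estimating $\eta$ in $L_1$, up to a logarithmic factor. Yang (1999) obtained such an equivalence for sufficiently rich classes under entropy conditions.

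Our estimators come from the minimax theorem. We make no claim about computing them.

Section 2 defines the two complexity measures, and Section 3 lists the assumptions. Norm losses are treated in Section 4, the oracle inequality in Section 5 and classification in Section 6. All proofs are collected in Section 7.

**2. Definition of the Fano modulus and the information bound.** We write $D(P\|P')$ for the Kullback divergence, $H$ for Shannon entropy and $I$ for mutual information, all with natural logarithms.

Let $T$ be an affine map from $\mathcal P$ to a real vector space with a seminorm $\|\cdot\|$, and put

$$\mathcal R_n=\inf_{\hat T}\sup_{P\in\mathcal P}\mathbf E_P\|\hat T-T(P)\|.$$

Estimators may be randomized. For real $t>0$, the *Fano modulus* $\omega_t$ is the supremum of all $\varepsilon\ge0$ for which there exist $M\ge2$ and $P_0,P_1,\dots,P_M\in\mathcal P$ with

$$\max_{1\le j\le M}tD(P_j\|P_0)\le\log M,\qquad \min_{1\le i<j\le M}\|T(P_i)-T(P_j)\|\ge\varepsilon.\tag{2.1}$$

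The center $P_0$ may coincide with one of the other laws.

For losses that are not distances, we replace separation by a rate–distortion function. A *prior* will always mean a finitely supported probability measure $\pi$ on $\mathcal P$. If $P$ has law $\pi$ and $Z$ is drawn from $P$, we put

$$P_\pi=\mathbf E_\pi P,\qquad \mathcal I(\pi)=I(P;Z)=\mathbf E_\pi D(P\|P_\pi).$$

Let $\mathcal A$ be a set of decisions, $L(P,a)\ge0$ a loss and $S(P)\ge0$ a benchmark, such as an approximation error. For $\theta\ge0$, the smallest remainder $r$ in an oracle inequality $\mathbf E_PL(P,\hat a)\le\theta S(P)+r$ based on $n$ observations is

$$r_n(\theta)=\inf_{\hat a}\sup_{P\in\mathcal P}\{\mathbf E_PL(P,\hat a)-\theta S(P)\}.$$

In particular, $r_n(0)$ is the minimax risk. The *information bound* is

$$\Phi_n(\theta)=\sup_\pi\Big\{\inf_{A:\ I(P;A)\le n\mathcal I(\pi)}\mathbf E L(P,A)-\theta\,\mathbf E_\pi S(P)\Big\}.\tag{2.2}$$

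Here $A$ ranges over finitely valued random decisions, jointly distributed with $P\sim\pi$. This is the usual rate–distortion form of Fano's method. The statistical experiment enters (2.1) and (2.2) only through the law of a single observation.

**3. Notation and assumptions.** Throughout, $n\ge2$, and $C$ denotes a universal constant that may change from line to line. We write $Z^s=(Z_1,\dots,Z_s)$ and $h^2(P,P')=\int(\sqrt{dP}-\sqrt{dP'})^2$. Recall that $h^2(P,P')\le D(P\|P')$.

ASSUMPTION A. The model $\mathcal P$ is convex. There exist a probability measure $\nu$ and a number $q_0\ge3$ such that every $P\in\mathcal P$ has a density $dP/d\nu\le q_0$.

No lower bound on the densities is needed. Assumption A holds for densities, or mixtures, from any bounded convex class. It also holds for binary regression with any fixed design law $Q$ and any convex class of regression functions. Since $\mathcal I(\pi)\le\mathbf E_\pi D(P\|W)$ for every probability measure $W$, it implies that $\mathcal I(\pi)\le\log q_0$.

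We call a convex model *symmetric* if there is a $P_*\in\mathcal P$ such that $2P_*-P\in\mathcal P$ for all $P\in\mathcal P$. Then $dP/dP_*\le2$, so Assumption A holds automatically.

The next assumption is used only for the oracle inequality.

ASSUMPTION B. The functions $L(\cdot,a)$, $a\in\mathcal A$, take values in $[0,1]$ and form a totally bounded set for the supremum norm on $\mathcal P$. For every prior $\pi$ and all $a,a'\in\mathcal A$,

$$\mathbf E_\pi L(P,a')\le \mathbf E_\pi L(P,a)+L(P_\pi,a'),\tag{3.1}$$

$$S(P_\pi)\le3\,\mathbf E_\pi[S(P)+L(P,a)].\tag{3.2}$$

Total boundedness serves only to apply the minimax theorem, and no covering number appears in the results. Inequality (3.1) holds for every excess risk $L(P,a)=R_P(a)-\inf_{b\in\mathcal A}R_P(b)$ with $R_P(a)$ affine in $P$. Indeed, the difference of the two expectations is then $R_{P_\pi}(a')-R_{P_\pi}(a)$. Inequality (3.2) is trivial for $S=0$. In Section 6 we use a benchmark that expresses the margin condition.

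**4. Minimax rates.** We first state the main result.

THEOREM 1. *Under Assumption* A, *for every affine map $T$ and every seminorm,*

$$\omega_n/128\le\mathcal R_n\le C\,\omega_n\,(\log n)^2\log(nq_0).\tag{4.1}$$

The constant is universal, so the model, its dimension and the norm may all depend on $n$. For symmetric models we can determine the largest possible gap.

THEOREM 2. *For every symmetric convex model, every affine map $T$ and every seminorm,*

$$\omega_n/128\le\mathcal R_n\le C\,\omega_n\log n.\tag{4.2}$$

*For each $n\ge4$ there is such a problem with $0<\omega_n<\infty$ and $\mathcal R_n\ge C^{-1}\omega_n\log n$.*

REMARK 1. If $\|T(P)-T(P')\|^2$ is comparable to $D(P\|P')$, then (2.1) leads to Le Cam's equation between $n\varepsilon^2$ and the local entropy. For $M=2$ it is a two-point modulus of continuity. In these two classical settings the known results have no logarithmic loss. Theorem 2 shows that a statement covering all norms must have one. Convexity is a substantive hypothesis: in nonconvex models, composite hypotheses can be needed even for linear functionals [Cai and Low (2004)].

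REMARK 2. Suppose that two models satisfying Assumption A are indexed affinely by the same convex set, and that their Kullback divergences agree up to a constant factor. By Lemma 2 below, their Fano moduli agree up to the same factor. Their minimax risks therefore agree in every norm, up to logarithmic factors. For example, estimating a density $f$ on $[0,1]^d$ from a convex class with $1/2\le f\le3/2$ has the same rate as binary regression with uniform design and $\eta=f/2$. No smoothness is required.

**5. An oracle inequality.** In this section and the next, let $K=\lceil\log_2(n^3\log q_0)\rceil$.

THEOREM 3. *Under Assumptions* A *and* B, *for $0\le\theta\le1/(3K)$,*

$$\Phi_n(\theta)\le r_n(\theta)\qquad\text{and}\qquad r_{2Kn}(6K\theta)\le2K\,\Phi_n(\theta)+1/n.\tag{5.1}$$

Thus the information bound is the optimal remainder, up to logarithmic factors in the remainder, the sample size and the coefficient of the benchmark. For $\theta=0$, the theorem characterizes the minimax excess risk of any learning problem that satisfies the two assumptions.

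**6. Classification and edge estimation.** Let $\mathcal P$ be a set of laws of $(X,Y)$ satisfying Assumption A, and let $\mathcal G$ be a class of candidate sets. We suppose that $\mathcal G$ is totally bounded for the distance $\nu(X\in G\triangle G')$, or that $\mathcal P$ is totally bounded in total variation. The first case covers classes of sets with unrestricted $\eta$. The second covers classes of regression functions, where $\mathcal G$ may consist of all measurable sets. Restrictions of both kinds may be combined. The loss is

$$L(P,G)=R_P(G)-\inf_{G'\in\mathcal G}R_P(G').$$

For given $\kappa$ and $\sigma$, we take as benchmark the *margin defect* $S(P)=\inf_{G\in\mathcal G}\Lambda(P,G)$, where

$$\Lambda(P,G)=\sup_{G'}\{Q^\kappa(G\triangle G')/\sigma-R_P(G')+R_P(G)\}\tag{6.1}$$

and $G'$ ranges over all measurable sets. We will see that (1.1) implies

$$S(P)\le2\inf_{G\in\mathcal G}\{R_P(G)-R_P(G^*)\}.\tag{6.2}$$

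In particular, the defect vanishes if (1.1) holds and $G^*\in\mathcal G$.

THEOREM 4. *This loss and benchmark satisfy Assumption* B, *so that* (5.1) *holds. Moreover, let $(\kappa_j,\sigma_j)$, $j=1,\dots,N$, be any list of margin parameters. Denote the corresponding defects by $S_j$ and the corresponding values of $\Phi_n(1/(3K))$ by $\Phi_{n,j}$, and put $x=1+\log N$. There is one classifier $\hat G\in\mathcal G$, based on $(2K+1)n$ observations, such that for all $P\in\mathcal P$,*

$$\mathbf E_PL(P,\hat G)\le\min_{j\le N}\Big\{5S_j(P)+4K\Phi_{n,j}+2\Big(\frac{4\sigma_j^{1/\kappa_j}x}{n}\Big)^{\kappa_j/(2\kappa_j-1)}\Big\}+\frac{4x}{n}.\tag{6.3}$$

Conversely, by (5.1), no classifier in $\mathcal G$ based on $n$ observations satisfies $\mathbf E_PL(P,\hat G)\le S_j(P)/(3K)+r$ throughout $\mathcal P$ with $r<\Phi_{n,j}$, even if it is designed for that particular $j$. The additional terms in (6.3) have the order of the parametric rate under (1.1). Since $N$ enters only through its logarithm, the list may be a very fine grid.

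REMARK 3. Under (1.1), inequalities (5.1) and (6.2) give an oracle inequality for $\mathbf E R_P(\hat G)-R_P(G^*)$ with leading constant $1+12K\theta$, which can be taken close to 1. This is the form obtained by Tsybakov and van de Geer (2005) for boundary fragments. Our optimality statement concerns inequalities that remain valid, at a cost proportional to the defect, when the assumptions hold only approximately. We do not assert a matching lower bound over the smaller set $\{S=0\}$.

REMARK 4. In edge estimation the loss is $Q(\hat G\triangle G^*)$. If $G^*\in\mathcal G$ and (1.1) holds, its expectation is at most $(\sigma\mathbf E_PL(P,\hat G))^{1/\kappa}$, so (6.3) also gives an adaptive edge estimator. For sharp edges, $\kappa=1$, the two losses differ by at most the factor $\sigma$.

Our last result shows that, for symmetric convex classes, a condition such as (1.1) is needed if classification is to be substantially easier than regression.

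THEOREM 5. *Let $Q$ be any design law, and let $\mathcal F$ be any convex class of regression functions that is closed under $\eta\mapsto1-\eta$. Let $\mathcal E_n$ be the minimax value of $\mathbf E R_P(\hat G)-R_P(G^*)$ over $\mathcal F$, and let $\mathcal R_n$ be the minimax risk for estimating $\eta\in\mathcal F$ in $L_1(Q)$. Then*

$$\mathcal E_n/2\le\mathcal R_n\le C(\mathcal E_n\log n+1/n).\tag{6.4}$$

**7. Proofs.** The upper bounds share one idea. We fix a prior and begin with a good decision that is allowed to depend on the unknown $P$. We then remove this dependence in stages. At each stage we replace $P$ by its conditional mean given the current decision. By convexity, these conditional means belong to the model. They can be made close to one another in Kullback divergence, so the absence of a Fano lower bound allows us to describe them with half as much information as before. After about $\log n$ stages almost no dependence remains.

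The errors of the stages must add up rather than multiply. For the excess risk this follows from (3.1). For a norm, we obtain it by taking as the decision a linear functional that separates two draws from the posterior.

Some ingredients are familiar. The use of the chain rule to find an observation that carries little information occurs in Yang and Barron (1999) and in Raghavendra and Tan (2012). Chaining with mutual information was studied by Asadi, Abbe and Verdú (2018). The exchangeability of the true parameter and a posterior draw is classical.

LEMMA 1. *Under Assumption* A, *for a finite set of decisions and a real-valued loss, the minimax risk is the supremum of the Bayes risks over all priors.*

PROOF. The randomized rules form a convex, weak-$*$ compact subset of a finite power of $L_\infty(\nu^n)$. The average risk is affine and continuous in the rule, and affine in the prior. The minimax theorem of Fan (1953) therefore applies. □

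Let $b_n$ be the supremum over all priors of the Bayes risk for the loss $\|\hat T-T(P)\|$.

LEMMA 2. *Under Assumption* A, *we have $\omega_u\le\omega_t\le(u/t)\omega_u$ for $0<t\le u$, and the diameter of $T(\mathcal P)$ is at most $n\omega_n$. Moreover,*

$$\omega_n/128\le b_n\le\mathcal R_n\le130\,b_n.\tag{7.1}$$

PROOF. Monotonicity of $\omega_t$ is clear. Replacing $P_j$ by $P_0+\lambda(P_j-P_0)$, with $0<\lambda\le1$, multiplies the separation in (2.1) by $\lambda$ and each divergence by at most $\lambda$. Taking $\lambda=t/u$ gives $\omega_t\le(u/t)\omega_u$. Any two laws have divergence at most $\log2$ from their midpoint, so the diameter is at most $\omega_1\le n\omega_n$.

Next take a family satisfying (2.1) with $t=n$, shrink it with $\lambda=1/16$, and put the uniform prior on $P_1,\dots,P_M$. For $M\ge3$, Fano's lemma shows that every test has error probability at least $1-1/16-\log2/\log3>1/4$. For $M=2$, Pinsker's inequality bounds the total variation distance between the two product laws by $2\sqrt{(\log2)/32}<1/2$, and the error probability again exceeds $1/4$. Hence $b_n\ge\frac14\cdot\frac{\varepsilon}{32}$, which proves the first inequality in (7.1). The second is trivial.

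For the third we may suppose that $b_n$, and hence $\omega_n$, is finite. Consider $M$ laws whose images under $T$ are pairwise more than $\omega_n$ apart. By Markov's inequality, at least half of them have divergence at most $2\log q_0$ from their average. If $M\ge2q_0^{2n}$, this contradicts the definition of $\omega_n$. Thus $T(\mathcal P)$ has a finite $\omega_n$-net. Moving an estimator $\hat T$ to the nearest point of this net gives an error of at most $2\|\hat T-T(P)\|+\omega_n$. By Lemma 1, $\mathcal R_n\le2b_n+\omega_n\le130b_n$. □

LEMMA 3. *Let $\mathcal P$ be convex, let $\pi$ be a prior and let $t>0$. There is a function $A$ of $P\sim\pi$, with values in $T(\mathcal P)$, such that*

$$H(A)\le4t\,\mathcal I(\pi),\qquad\mathbf E\|T(P)-A\|\le2\omega_t.$$

*If $t\mathcal I(\pi)\le\log2$, one may take $A=T(P_\pi)$.*

PROOF. Put $d(P)=tD(P\|P_\pi)/\log2$. Applying (2.1) to the two laws $P_\pi$ and $P_\pi+(P-P_\pi)/\max\{1,d(P)\}$, with center $P_\pi$, gives

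$$\|T(P)-T(P_\pi)\|\le(1+d(P))\,\omega_t.$$

This settles the case $\mathbf Ed(P)\le1$.

Suppose now that $\mathbf Ed(P)>1$, and let $k(P)=\max\{1,\lceil d(P)\rceil\}$. Among the support points with $k(P)=k$, choose a maximal family whose images are pairwise more than $\omega_t$ apart. By (2.1) it has fewer than $2^k$ members. Let $A$ be the nearest of these images to $T(P)$, so that $\|T(P)-A\|\le\omega_t$. Giving weight $4^{-k}$ to each member of the $k$th family defines a measure of total mass at most 1. Therefore

$$H(A)\le2\log2\cdot\mathbf Ek(P)\le2\log2\cdot(1+\mathbf Ed(P))\le4t\,\mathcal I(\pi).\qquad\square$$

LEMMA 4. *Under Assumption* A, *for every prior $\pi$ and $0<\gamma<1$,*

$$\mathcal I(\pi)\le\{2+\log(q_0/\gamma)\}\{\mathbf E_\pi h^2(P,P_\pi)+2\gamma\}.$$

PROOF. We use the inequality $D(P\|W)\le(2+\log\|dP/dW\|_\infty)h^2(P,W)$ [Birgé and Massart (1998)]. It follows by integrating $y\log y-y+1\le(2+\log_+y)(\sqrt y-1)^2$. Take $W=(1-\gamma)P_\pi+\gamma\nu$. Then $dP/dW\le q_0/\gamma$, and convexity gives $h^2(P,W)\le h^2(P,P_\pi)+2\gamma$. Finally, $\mathcal I(\pi)\le\mathbf E_\pi D(P\|W)$. □

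From now on, a *functional* is a linear map $f$ with $|f(v)|\le\|v\|$ for all $v$. By the Hahn–Banach theorem, each $v$ has a *norming* functional, that is, one with $f(v)=\|v\|$.

LEMMA 5. *Let $\mathcal P$ be convex and let $(P,P',J)$ be finitely valued, with $P,P'\in\mathcal P$. Put $V=T(P)-T(P')$, and let $\pi_1$ and $\pi_2$ be the laws of $\mathbf E[P|J]$ and $\mathbf E[P'|J]$. For each $t>0$ there is a random functional $J'$, determined by $J$, such that*

$$H(J')\le4t\{\mathcal I(\pi_1)+\mathcal I(\pi_2)\},\qquad\mathbf EJ'(V)\ge\mathbf E\|\mathbf E[V|J]\|-8\omega_t.$$

PROOF. Apply Lemma 3 to $\pi_1$ and $\pi_2$, obtaining $A_1$ and $A_2$, and let $J'$ be a norming functional of $A_1-A_2$. The entropy bound is immediate. With $\bar V=\mathbf E[V|J]$ we have $\mathbf E\|\bar V-(A_1-A_2)\|\le4\omega_t$, and

$$\mathbf EJ'(V)=\mathbf EJ'(\bar V)\ge\mathbf E\|\bar V\|-2\,\mathbf E\|\bar V-(A_1-A_2)\|.\qquad\square$$

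We will apply such constructions conditionally on the data, and this raises no measurability problem. The conditional law is a point $w$ of a finite-dimensional simplex. For a fixed finitely valued map or kernel, all entropies, informations, mean squared Hellinger distances and expected losses below are continuous in $w$. After we add some slack to make the required inequalities strict, the choice made at $w$ works in a neighborhood of $w$. By compactness, finitely many choices suffice, and they can be selected by a Borel partition of the simplex.

Given a prior $\pi$, the *posterior pair* is constructed as follows. Draw $P$ from $\pi$, draw $Z^n$ from $P^n$, and draw $P'$ from the posterior given $Z^n$, conditionally independently of $P$. The joint law is invariant under exchanging $P$ with $P'$ and under permuting the observations. Since $T(P')$ is a randomized estimator, the Bayes risk is at most $\mathbf E\|V\|$, where $V=T(P)-T(P')$. By symmetry,

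$$\mathbf E[V|Z^s]=0,\qquad0\le s\le n.\tag{7.2}$$

PROOF OF THEOREM 1. The lower bound is in Lemma 2. For the upper bound we may assume that $0<\omega_n<\infty$. Put $\ell=\lceil2\log_2n\rceil+1$. If $n<\ell$, a constant estimator has risk at most $n\omega_n\le\ell\omega_n$. Otherwise set

$$m=\lfloor n/\ell\rfloor,\qquad\gamma=n^{-2},\qquad\lambda=2+\log(q_0n^2),\qquad t=m/(64\lambda).$$

By Lemma 2, $0<\omega_t\le128\ell\lambda\omega_n$.

Fix a prior and form its posterior pair. For $k=1,\dots,\ell$ we construct an integer $s_k\le(k-1)m$ and a finitely valued random functional $J_k$, determined by $(P,P',Z^{s_k})$, such that

$$\mathbf EJ_k(V)\ge\mathbf E\|V\|-9k\omega_t,\qquad H_k:=H(J_k|Z^{s_k})\le2^{1-k}n+1/n.\tag{7.3}$$

For $k=1$, take $s_1=0$ and apply Lemma 5 with $J=(P,P')$. The resulting entropy is at most $8t\log q_0\le n$.

Suppose that $J=J_k$ has been constructed, with $k<\ell$. For $s_k\le s<s_k+m$, put

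$$\alpha_s=I(J;Z_{s+1}|Z^s),\quad\beta_s=I(J;Z_{s+1}|P,Z^s),\quad\beta'_s=I(J;Z_{s+1}|P',Z^s).$$

By the chain rule, each of these three sequences has sum at most $H_k$. We can thus choose $s=s_{k+1}$ in this range such that

$$2\alpha_s+\beta_s+\beta'_s\le4H_k/m.\tag{7.4}$$

Let $W$ be the conditional law of $Z_{s+1}$ given $(J,Z^s)$, and write

$$P_J=\mathbf E[P|J,Z^s],\qquad P'_J=\mathbf E[P'|J,Z^s],\qquad\bar P=\mathbf E[P|Z^s]=\mathbf E[P'|Z^s].$$

The conditional law of $Z_{s+1}$ given $Z^s$ is $\bar P$, so $\alpha_s=\mathbf ED(W\|\bar P)$. Its conditional law given $(P,Z^s)$ is $P$. Joint convexity of the divergence, applied conditionally on $(J,Z^s)$, gives

$$\beta_s=\mathbf ED\big(\mathrm{Law}(Z_{s+1}|J,P,Z^s)\,\|\,P\big)\ge\mathbf ED(W\|P_J).$$

Since $(P',Z^n)$ has the same law as $(P,Z^n)$, we also have $\beta'_s\ge\mathbf ED(W\|P'_J)$. The triangle inequality for $h$ and (7.4) now yield

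$$\mathbf E\{h^2(P_J,\bar P)+h^2(P'_J,\bar P)\}\le2(2\alpha_s+\beta_s+\beta'_s)\le8H_k/m.$$

Apply Lemma 5 conditionally on $Z^s$. Both priors in that lemma have mean $\bar P$, and we bound their information by Lemma 4. Allowing the slack needed for measurability, we obtain $J_{k+1}$ with

$$H_{k+1}\le4t\lambda(8H_k/m+5\gamma)\le H_k/2+1/(2n).$$

Since $\mathbf E\|\mathbf E[V|J_k,Z^s]\|\ge\mathbf EJ_k(V)$, we also obtain

$$\mathbf EJ_{k+1}(V)\ge\mathbf EJ_k(V)-9\omega_t.$$

This completes the induction.

At the last stage $H_\ell\le2/n$. Let $\hat J$ be the most probable value of $J_\ell$ given $Z^{s_\ell}$. A law whose largest atom is $p$ has entropy at least $\log(1/p)\ge1-p$, so $\mathbf P(J_\ell\ne\hat J)\le2/n$. By (7.2), $\mathbf E\hat J(V)=0$. As $\|V\|\le n\omega_n$, it follows that $\mathbf EJ_\ell(V)\le4\omega_n$. Now (7.3) gives

$$\mathbf E\|V\|\le9\ell\omega_t+4\omega_n\le C\ell^2\lambda\,\omega_n.$$

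The prior was arbitrary, so (4.1) follows from (7.1). □

In a symmetric model, differences of laws can be moved to the center of symmetry. This makes conditioning on the data unnecessary.

LEMMA 6. *Let $\mathcal P$ be convex and symmetric about $P_*$, and write $T_*(P)=T(P)-T(P_*)$. Take any set of functionals as decisions, with loss $\|T_*(P)\|-f(T_*(P))$, and let $\Phi_n^\circ$ be the corresponding information bound at $\theta=0$. For every integer $\ell\ge1$,*

$$b_n\le8\ell\,\Phi_n^\circ+8\sup_\pi\mathbf E_\pi\|T_*(P)\|,$$

*where the supremum is over priors with $P_\pi=P_*$ and $\mathcal I(\pi)\le2^{-\ell}\log2$.*

PROOF. Form the posterior pair of an arbitrary prior, and put $U=P_*+(P-P')/8$. Then $U\in\mathcal P$, $\mathbf EU=P_*$ and $T_*(U)=V/8$.

Let $J$ be finitely valued and conditionally independent of $Z^n$ given $(P,P')$. Put $P_J=\mathbf E[P|J]$ and $P'_J=\mathbf E[P'|J]$. Let $W$ be the conditional law of $Z_i$ given $J$, which does not depend on $i$. The observations are independent given $P$, so

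$$I(J;P,P')\ge I(J;Z^n|P)\ge\sum_{i=1}^nI(J;Z_i|P)\ge n\,\mathbf ED(W\|P_J).$$

The same holds with $P'_J$. Hence $\mathbf Eh^2(P_J,P'_J)\le4I(J;P,P')/n$. The densities $p_J$ and $p'_J$ with respect to $P_*$ are at most 2. Bounding the Kullback divergence by the $\chi^2$ divergence, we find

$$\mathbf ED(\mathbf E[U|J]\,\|\,P_*)\le\frac1{64}\mathbf E\int(p_J-p'_J)^2dP_*\le\frac18\mathbf Eh^2(P_J,P'_J)\le\frac{I(J;P,P')}{2n}.\tag{7.5}$$

Fix $\varepsilon>0$ and start from $J_0=(P,P')$. Given $J_k$, write $U_k=\mathbf E[U|J_k]$ and $I_k=\mathbf ED(U_k\|P_*)$. Note that $I_0\le\log2$. Applying (2.2) to the law of $U_k$, we generate from $U_k$ a random functional $J_{k+1}$ with $I(U_k;J_{k+1})\le nI_k$ and

$$\mathbf E\|T_*(U_k)\|-\Phi_n^\circ-\varepsilon\le\mathbf EJ_{k+1}(T_*(U_k))=\mathbf EJ_{k+1}(T_*(U_{k+1}))\le\mathbf E\|T_*(U_{k+1})\|.$$

The equality holds because $\mathbf E[U_k|J_{k+1}]=U_{k+1}$. By data processing and (7.5), $I_{k+1}\le I_k/2$. Sum over $k=0,\dots,\ell-1$ and let $\varepsilon\to0$. □

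PROOF OF THEOREM 2. Use Lemma 6 with all functionals and $\ell=\lceil\log_2n\rceil$. A norming functional of $A-T(P_*)$ has loss at most $2\|T(P)-A\|$. Lemmas 2 and 3 therefore give $\Phi_n^\circ\le4\omega_{n/4}\le16\omega_n$. By the last assertion of Lemma 3, the supremum in Lemma 6 is at most $2\omega_n$. Together with (7.1), this proves (4.2).

For the example, let $d=\lfloor(\log_2n)/2\rfloor$ and $u=\sqrt{d/n}$. The design consists of $d$ blocks, the $k$th of which has $2^k$ points of mass $1/(d2^k)$. The model is binary regression with $\eta=(1+g)/2$ and $|g|\le1/2$, and $T(P)=g$. Write $|g|_k$ for the root mean square of $g$ on block $k$, and put

$$\|g\|=\sum_{k=1}^d2^{-k/2}|g|_k.$$

Let the values of $g$ be independent, and uniform on $\{\pm a_k\}$ in block $k$, where $a_k=2^{k/2}u/4\le1/4$. Two sample laws that differ in one sign have divergence at most $(16/3)a_k^2n/(d2^k)=1/3$, and hence total variation distance less than $1/2$. Every estimator thus has mean absolute error at least $a_k/2$ at each point of block $k$. Summing over the blocks gives $\mathcal R_n\ge du/8$.

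It remains to show that $\omega_n\le Cu$. Let $g_0,\dots,g_M$ satisfy (2.1) with $t=n$, and define the integer $k_0$ by $2^{k_0}\le(\log M)/4<2^{k_0+1}$. Pinsker's inequality, applied at each design point, gives

$$|g_j-g_0|_k\le u\sqrt{2\log M}\le a:=4u2^{k_0/2}$$

for all $j$ and $k$. For each block $k\le k_0$, cover this ball of dimension $2^k$ by at most $(3\cdot2^{k_0-k})^{2^k}$ balls of radius $2^{k-k_0}a$. The logarithm of the number of combinations is at most $2^{k_0+1}\log6<\log M$. Two of $g_1,\dots,g_M$ therefore share all their covering balls, and their distance is at most

$$2a\Big\{\sum_{k\le k_0}2^{k/2-k_0}+\sum_{k>k_0}2^{-k/2}\Big\}\le48u.\qquad\square$$

PROOF OF THEOREM 3. For any prior and any rule $\hat a$ we have $I(P;\hat a)\le I(P;Z^n)\le n\mathcal I(\pi)$. The loss is bounded and $\pi$ has finite support, so $\hat a$ can be replaced by a finitely valued function of itself with an arbitrarily small change in risk. This proves the first inequality.

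For the second, fix $\varepsilon>0$ and write $\Phi=\Phi_n(\theta)$. We first describe one stage. Let $(P,J)$ be finitely valued, with $J\in\mathcal A$, and let $Z$ have conditional law $P$ given $(P,J)$. The law of $P_J=\mathbf E[P|J]$ is a prior with information $I(J;Z)$. By (2.2), we can generate a decision $A$ from $P_J$ such that $I(P_J;A)\le nI(J;Z)$ and

$$\mathbf EL(P_J,A)<\Phi+\theta\,\mathbf ES(P_J)+\varepsilon.$$

Given $(J,A)$, the mean of $P$ is still $P_J$. Apply (3.1) and (3.2) conditionally, with $a=J$ and $a'=A$. Together with data processing, this gives

$$\begin{aligned}I(P;A)&<nI(J;Z)+\varepsilon,\\ \mathbf EL(P,A)&<(1+3\theta)\mathbf EL(P,J)+\Phi+3\theta\,\mathbf ES(P)+\varepsilon.\end{aligned}\tag{7.6}$$

Now fix a prior $\pi$, draw $P$ and then $Z_1,Z_2,\dots$, and put $\Delta=\Phi+3\theta\mathbf E_\pi S(P)+\varepsilon$, which is positive by (2.2). We construct integers $s_k\le2n(k-1)$ and decisions $J_k$, generated from $(P,Z^{s_k})$ and independent randomization. Write

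$$e_k=\mathbf EL(P,J_k),\qquad I_k=I(P;J_k|Z^{s_k}).$$

With $s_1=0$, definition (2.2) provides $J_1$ with $e_1\le\Delta$ and $I_1\le n\log q_0$.

For $s\ge s_k$, the observation $Z_{s+1}$ is conditionally independent of $(J_k,Z^s)$ given $P$. Therefore

$$I(P;J_k|Z^s)-I(P;J_k|Z^{s+1})=I(J_k;Z_{s+1}|Z^s).$$

Summing over $s_k\le s<s_k+2n$, we find an $s=s_{k+1}$ for which the right-hand side is at most $I_k/(2n)$. Apply (7.6) conditionally on $Z^s$ and integrate. This produces $J_{k+1}$ with

$$I_{k+1}\le I_k/2+\varepsilon,\qquad e_{k+1}\le(1+1/K)e_k+\Delta.$$

Consequently $I_K\le2n^{-2}+2\varepsilon$ and $e_K\le K\{(1+1/K)^K-1\}\Delta\le2K\Delta$.

Draw $\hat a$ from the conditional law of $J_K$ given $Z^{s_K}$. This rule uses only the data. The divergence of the law of $(P,Z^{s_K},J_K)$ from that of $(P,Z^{s_K},\hat a)$ is $I_K$. By Pinsker's inequality,

$$\mathbf EL(P,\hat a)\le2K\Delta+\sqrt{n^{-2}+\varepsilon}.$$

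Letting $\varepsilon\to0$, we see that the Bayes risk for the loss $L-6K\theta S$ and $2Kn$ observations is at most $2K\Phi+1/n$, for every prior. By total boundedness, we may restrict to a finite set of decisions at an arbitrarily small cost, uniformly in the prior. Lemma 1 completes the proof. □

PROOF OF THEOREM 4. Inequality (3.1) was checked in Section 3. Total boundedness follows in the first case from $|L(P,G)-L(P,G')|\le q_0\nu(X\in G\triangle G')$. In the second case it follows from the Arzelà–Ascoli theorem, since the losses are uniformly Lipschitz in $P$ for total variation.

To check (3.2), fix $P$ and two sets $G$ and $G_0$. Put $\Lambda_0=\Lambda(P,G_0)$ and $F=G\triangle G_0$. The set function $\mu(B)=R_P(G_0\triangle B)-R_P(G_0)$ is a signed measure, and $\mu(B)\ge Q^\kappa(B)/\sigma-\Lambda_0$ for all $B$. Hence

$$R_P(G\triangle B)-R_P(G)=\mu(B)-2\mu(F)+2\mu(F\setminus B)\ge Q^\kappa(B)/\sigma-3\Lambda_0-2\mu(F).$$

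In other words,

$$\Lambda(P,G)\le3\Lambda(P,G_0)+2\{R_P(G)-R_P(G_0)\}.\tag{7.7}$$

Taking $G_0=G^*$ proves (6.2). Taking the infimum over $G_0\in\mathcal G$ gives $\Lambda(P,G)\le3S(P)+2L(P,G)$ for $G\in\mathcal G$. Since $\Lambda(\cdot,G)$ is convex, we have $S(P_\pi)\le\mathbf E_\pi\Lambda(P,G)$, and (3.2) follows.

Adaptation is obtained by hold-out selection, as in Blanchard and Massart (2006). By Theorem 3, the first $2Kn$ observations give classifiers $\hat G_1,\dots,\hat G_N$ whose losses $L_j=L(P,\hat G_j)$ satisfy

$$\mathbf EL_j\le2S_j(P)+2K\Phi_{n,j}+4/(3n).\tag{7.8}$$

Let $\hat G$ be the one with the fewest errors on the remaining $n$ observations, and let $\hat L$ be its loss. Fix $j$, condition on the candidates and omit the index $j$ from $\kappa$, $\sigma$ and $S$.

For every $G_0\in\mathcal G$, definition (6.1) gives $Q^\kappa(\hat G_i\triangle G_0)\le\sigma\{\Lambda(P,G_0)+L_i\}$. Thus, whenever $L_i\ge L_j$,

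$$Q(\hat G_i\triangle\hat G_j)\le2\{\sigma(S+L_i)\}^{1/\kappa}.$$

The left-hand side bounds the variance of the difference of the two error indicators. By Bernstein's inequality and a union bound, with probability at least $1-Ne^{-y}$,

$$\hat L\le L_j+v(S+\hat L)^{1/(2\kapp a)}+y/n,\qquad v^2=4\sigma^{1/\kappa}y/n.$$

By Young's inequality, the middle term is at most $(S+\hat L)/2+v^{2\kappa/(2\kappa-1)}$. On the same event, therefore,

$$\hat L\le2L_j+S+2(4\sigma^{1/\kappa}y/n)^{\kappa/(2\kappa-1)}+2y/n.$$

The term $y/n$ from Bernstein's inequality can in fact be taken to be $2y/(3n)$, because the centered differences are bounded by 2. So the last term may be replaced by $4y/(3n)$. The right-hand side is increasing and concave in $y$, so integrating the tail bound allows us to replace $y$ by $x=1+\log N$ in expectation. Inserting (7.8) and using $8/(3n)+4x/(3n)\le4x/n$ gives (6.3). □

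PROOF OF THEOREM 5. The plug-in classifier $\{\hat\eta>1/2\}$ has excess risk at most $2\|\hat\eta-\eta\|_{L_1(Q)}$, which gives the first inequality.

The model is symmetric about the law $P_*$ with $\eta=1/2$. Apply Lemma 6 with $T_*(P)=\eta-1/2$, the $L_1(Q)$ norm and the functionals $f_G(v)=\int(2\cdot\mathbb 1_G-1)v\,dQ$. The loss of $f_G$ is exactly $R_P(G)-R_P(G^*)$. The first paragraph of the proof of Theorem 3 then gives $\Phi_n^\circ\le\mathcal E_n$. Also, $\|T_*(P)\|$ is the total variation distance between $P$ and $P_*$. For $\ell=\lceil2\log_2n\rceil$, Pinsker's and Jensen's inequalities bound the supremum in Lemma 6 by $1/n$. The second inequality now follows from (7.1). □
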